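\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Dihedral Rigidity without Spin]{Dihedral Rigidity without a Spin Assumption by Iterated Jang Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Gromov's dihedral rigidity conjecture for manifolds with polyhedral boundary in all dimensions, with no spin assumption. We also prove its hyperbolic version, and a version for initial data sets that does not require matching angles.
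\end{abstract}

\maketitle

\section{Introduction}

Gromov's dihedral rigidity conjecture~\cite[Section 2.2]{GromovCorners} asserts that only flat metrics can compete with a Euclidean convex polytope in scalar curvature, mean curvature and dihedral angles at the same time. In its general form, the competitor is any manifold with polyhedral boundary that maps to the polytope with nonzero degree, taking faces into faces.

Li~\cite{Li,LiPrism} treated certain cones and prisms by minimal hypersurfaces. The results for general polytopes rest on Dirac operators. Wang, Xie, and Yu~\cite{WXY,WXYThree} and Wang and Xie~\cite{WXFlat} approach the problem for spin manifolds through index theory on singular spaces. Brendle~\cite{Brendle} and Brendle and Wang~\cite{BrendleWang} introduced smooth approximations, which Bi~\cite{Bi} recently used to prove the conjecture for every metric on the polytope itself. Hyperbolic versions appear in~\cite{LiParabolic,WXWarped,ChaiWanHyp}. For initial data sets on a polytope, B\"ar, Brendle, Chow, and Hanke~\cite{BBCH} and Chai and Wan~\cite{ChaiWan} obtained rigidity when the angles equal the Euclidean ones. For smooth boundaries, Wang, Wang, Xie, and Zhu~\cite{WWXZ} have removed the spin assumption from scalar-mean rigidity; see~\cite{JiangWang,Lu} for related hyperbolic results.

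In this paper, we remove the spin assumption in the presence of arbitrary convex corners. The model may be Euclidean or hyperbolic, and its faces may be curved. We first describe the setting.

Let \(n\geq3\), and let \(M\) be a compact connected subset of an oriented smooth \(n\)-manifold. We assume that \(M\) has \emph{polyhedral boundary} in the following sense. The boundary is a union of nonempty closed sets \(F_1,\dots,F_m\), the faces. Each point of \(M\) is the origin of a chart in which \(M\) is a convex polyhedral cone with nonempty interior, and the faces meeting the chart are the facets of this cone, one for each facet. Write the cone as \(\mathcal C\times\R^d\), where \(\mathcal C\) contains no line. The points with a given \(d\) form the stratum of codimension \(n-d\). Points of codimension two are called edge points. An object on \(M\) or \(F_a\) is smooth if it extends smoothly to a neighborhood.

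Let \(g\) be a smooth metric on \(M\) with scalar curvature \(R_g\). Let \(\nu_a\) be the outward unit normal of \(F_a\) and \(H_a=\dv_{F_a}\nu_a\) its mean curvature. The model is given by smooth maps \(N_a:F_a\to\mathbb S^{n-1}\), and \(\|dN_a\|_{\tr}\) denotes the sum of the singular values of \(dN_a\). We make two assumptions throughout. First, there is a continuous map \(q:M\to\R^n\) with
\begin{equation}\label{eq:degree}
\ip{q}{N_a}>0\quad\text{on each }F_a,\qquad \deg(q,M^\circ,0)\neq0.
\end{equation}
Second, the interior dihedral angles are at most those of the model:
\begin{equation}\label{eq:angle}
\ip{\nu_a}{\nu_b}\leq\ip{N_a}{N_b}\qquad\text{at every edge point of }F_a\cap F_b.
\end{equation}
For example, let \(f:M\to P\) be a map of nonzero degree to a compact convex polytope that takes each face into a facet, and let \(N_a\) be the outward normal of that facet. Then \(dN_a=0\), and \eqref{eq:degree} holds with \(q=f-p_0\) for any \(p_0\in P^\circ\).

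\begin{theorem}\label{thm:main}
Let \(p\in\R^n\). Suppose that \eqref{eq:degree} and \eqref{eq:angle} hold, and that
\[
R_g\geq-n(n-1)|p|^2\quad\text{on }M,\qquad
H_a\geq\|dN_a\|_{\tr}+(n-1)\ip{p}{N_a}\quad\text{on }F_a.
\]
Then there are a diffeomorphism \(\Phi\) from \(M\) onto a convex domain in \(\R^n\) and a constant \(c>\max\ip{p}{\Phi}\) such that
\[
g=\bigl(c-\ip{p}{\Phi}\bigr)^{-2}\,\Phi^*g_{\R^n},
\]
and \(N_a\) is the Euclidean outward unit normal of \(\Phi(F_a)\). In particular, \(g\) has constant curvature \(-|p|^2\), and \(\ip{\nu_a}{\nu_b}=\ip{N_a}{N_b}\) on all of \(F_a\cap F_b\). If the \(N_a\) are constant, then \(\Phi(M)\) is a convex polytope.
\end{theorem}

For \(p=0\) and constant \(N_a\), this is the general form of the conjecture. The further specialization \(M=P\) gives the theorem of~\cite{Bi}. For \(p\neq0\), the model is a Euclidean convex body in the upper half-space model of hyperbolic space.

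Theorem~\ref{thm:main} is derived from a statement about initial data sets. For a symmetric two-tensor \(k\), put
\[
2\mu=R_g+(\tr k)^2-|k|^2,\qquad J=\dv k-d\tr k.
\]

\begin{theorem}\label{thm:dec}
Fix a unit vector \(e\in\R^n\), and define \(\theta_a\in[0,\pi]\) by \(\cos\theta_a=\ip{e}{N_a}\). Suppose that \eqref{eq:degree} and \eqref{eq:angle} hold, that \(\mu\geq|J|\) on \(M\), and that
\begin{equation}\label{eq:tilted}
H_a\geq\|dN_a\|_{\tr}+\cos\theta_a\,\tr_{F_a}k+\sin\theta_a\,\bigl|k(\nu_a,\cdot)|_{TF_a}\bigr|\qquad\text{on }F_a.
\end{equation}
Then there is a smooth function \(u\) with nowhere vanishing gradient such that
\[
\nabla^2u=|\nabla u|\,k,
\]
and the level sets of \(u\) are flat. Their unit normal \(\xi=\nabla u/|\nabla u|\) satisfies \(\mu=J(\xi)\) on \(M\) and \(\ip{\xi}{\nu_a}=\cos\theta_a\) on \(F_a\). Moreover, equality holds in \eqref{eq:angle} and \eqref{eq:tilted}.
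\end{theorem}

Chai and Wan~\cite{ChaiWan} obtained such a foliation for \(M=P\) and matching angles, with the opposite sign convention for \(k\). They also derive curvature identities transverse to the leaves, which we do not pursue.

The proof uses no spinors, and it constructs no minimizing hypersurfaces. Apart from standard analysis, its one external input is the cube inequality, proved in all dimensions in the preprint of Bi and Zhu~\cite{BiZhu}. In Section~\ref{sec:interior} we stretch the metric by \(n\) successive Jang graphs until that inequality applies. The regularized Jang equation and the underlying curvature identity are due to Schoen and Yau~\cite{SchoenYau}. The prescribed functions play the role of Gromov's \(\mu\)-bubble potentials~\cite{GromovLectures}, and the drift that we carry along is modeled on the weights in~\cite{BrendleWangPMT,BiZhu}. Section~\ref{sec:boundary} converts the boundary conditions into interior ones. Near strata of codimension at least three we use Bi's idea~\cite{Bi} of contracting the normals toward \(q\) with a logarithmic cutoff. In Section~\ref{sec:rigidity}, parallel vector fields arise as Lagrange multipliers, in the spirit of Bartnik~\cite{Bartnik} and Huang and Lee~\cite{HuangLee}.

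\section{Jang graphs and an interior obstruction}\label{sec:interior}

For a metric \(g\) and a vector field \(X\), set
\[
S(g,X)=R_g+2\dv X-|X|^2.
\]
In this section two-tensors need not be symmetric. We write \(kU=k(U,\cdot)^\sharp\), \(k^tU=k(\cdot,U)^\sharp\), and \((\dv k)(U)=\sum_i(\nabla_{\epsilon_i}k)(\epsilon_i,U)\) for an orthonormal frame \(\epsilon_i\). The maximum norm on \(\R^n\) is \(|\cdot|_\infty\).

\subsection{The cube inequality}

The following weighted form of Gromov's cube inequality~\cite{GromovLectures} is \cite[Theorem B]{BiZhu}, with the base a point and \(\lambda=-1\).

\begin{theorem}[Bi--Zhu]\label{thm:cube}
Let \((D^n,g)\) be a compact oriented Riemannian manifold with boundary. Let \(F:(D,\partial D)\to([-1,1]^n,\partial[-1,1]^n)\) be smooth and of nonzero degree, and let \(d_i\) be the distance between \(\{F_i=-1\}\) and \(\{F_i=1\}\). If \(R_g+2\Delta f-\frac n{n+1}|df|^2\geq\sigma\) for a smooth function \(f\) and a constant \(\sigma\), then \(\sigma\leq8\pi^2\sum_id_i^{-2}\).
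\end{theorem}

\begin{lemma}\label{lem:cube}
Let \(\Omega\) be a relatively compact open subset of an oriented Riemannian \(n\)-manifold. Let \(u:\overline\Omega\to\R^n\) be smooth, with \(|du_i|\leq1\), with \(|u|_\infty>L>0\) on \(\partial\Omega\), and with \(\deg(u,\Omega,0)\neq0\). If \(S(g,X)\geq\sigma\) on \(\{|u|_\infty\leq L\}\), then \(\sigma\leq8\pi^2n/L^2\).
\end{lemma}

\begin{proof}
Choose smooth compact domains with
\[
\{|u|_\infty\leq L/2\}\subset D_1^\circ,\qquad D_1\subset D_2^\circ,\qquad D_2\subset\{|u|_\infty<L\}.
\]
For \(\varphi\) vanishing on \(\partial D_2\), integration by parts gives
\[
\int_{D_2}\bigl(4|\nabla\varphi|^2+R_g\varphi^2\bigr)=\int_{D_2}\bigl(S(g,X)\varphi^2+|2\nabla\varphi+\varphi X|^2\bigr)\geq\sigma\int_{D_2}\varphi^2.
\]
Let \(\varphi>0\) be a first Dirichlet eigenfunction of \(-4\Delta+R_g\) on each component of \(D_2\). Then \(f=-2\log\varphi\) satisfies \(R_g+2\Delta f-|df|^2\geq\sigma\) on \(D_1\). Let \(\vartheta:\R\to[-1,1]\) be smooth, odd and nondecreasing, with \(\vartheta(s)=1\) exactly when \(s\geq1/2\). The map \(F_i=\vartheta(u_i/L)\) has nonzero degree on some component of \(D_1\), and \(d_i\geq L\). Now apply Theorem~\ref{thm:cube}.
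\end{proof}

\subsection{The regularized Jang equation}

Let \((\widehat M,g)\) be a closed \(n\)-manifold with a vector field \(X\) and a two-tensor \(k\). For a function \(u\), put
\[
v=\frac{\nabla u}{\sqrt{1+|\nabla u|^2}},\qquad \Theta(u)=\dv v-\ip Xv+k(v,v).
\]

\begin{lemma}\label{lem:jang}
For every \(\tau>0\) and every smooth function \(\psi\), the equation \(\Theta(u)=\tau u-\psi\) has a smooth solution. If \(\delta\) is less than the injectivity radius, then
\begin{equation}\label{eq:barrier}
\inf_{B_\delta(x)}\psi-C\leq\tau u(x)\leq\sup_{B_\delta(x)}\psi+C,
\end{equation}
where \(C\) depends only on \(g,X,k,\delta\).
\end{lemma}

\begin{proof}
We argue as in~\cite{SchoenYau}. The maximum principle gives \(\tau|u|\leq\sup|\psi|\). Next,
\[
\nabla_{\nabla u}(\dv v)=\dv(\nabla_{\nabla u}v)-\tr(\nabla v\circ\nabla^2u)-\operatorname{Ric}(\nabla u,v).
\]
Here \(\nabla v=G\circ\nabla^2u\) for a positive definite symmetric \(G\), so the trace is nonnegative and \(\nabla_{\nabla u}v=\frac12G\nabla|\nabla u|^2\). At a maximum of \(|\nabla u|\), the last field vanishes and has nonpositive divergence. Differentiating the equation along \(\nabla u\) therefore gives \(\tau|\nabla u|^2\leq C|\nabla u|\) there. The equation is thus uniformly elliptic, and standard estimates~\cite{GT} bound all derivatives of \(u\). The linearization has zeroth-order coefficient \(-\tau\), so it is invertible. The continuity method along \((sX,sk,s\psi)\), starting from \(u=0\), gives a solution.

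Let \(w=(\delta^2-d(x,\cdot)^2)^{1/2}\). Its associated field \(v\) is \(-\nabla d(x,\cdot)^2/(2\delta)\), so \(|\Theta(\pm w)|\leq C\) on \(B_\delta(x)\). Since \(w\) has infinite slope at the boundary, \(u-w\) attains its minimum over the closed ball at an interior point \(x'\). There \(\tau u-\psi\geq\Theta(w)\geq-C\). Also \(u(x)\geq u(x')\), because \(w(x)\geq w(x')\). This proves the first inequality in \eqref{eq:barrier}. The second follows in the same way from \(u+w\).
\end{proof}

Let \(\Gamma\subset\widehat M\times\R\) be the graph of a smooth function \(u\). We identify it with \(\widehat M\), so that its metric is \(\hat g=g+du^2\). Pull \(X\) and \(k\) back to the product. Let \(\nu\) be the downward unit normal, extended by vertical translation; its horizontal part is \(v\). Write \(h\) and \(H\) for the second fundamental form and mean curvature of \(\Gamma\), and \(\top\) for tangential parts. Set
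\[
\alpha=\nabla_\nu\nu,\qquad \zeta=(k^t\nu)^\top,\qquad\zeta'=(k\nu)^\top,\qquad \widehat X=X^\top+\alpha-\zeta.
\]

\begin{lemma}\label{lem:identity}
With \(\Theta=\Theta(u)\),
\[
\begin{aligned}
S(\hat g,\widehat X)={}&S(g,X)+\Theta^2+2d\Theta(v)-|k|^2+2k(X,v)-2(\dv k)(v)\\
&+|h-k^\top|^2+|\alpha-\zeta'|^2.
\end{aligned}
\]
\end{lemma}

\begin{proof}
Put \(X_\nu=\ip X\nu\) and \(k_{\nu\nu}=k(\nu,\nu)\), so that \(\Theta=H-X_\nu+k_{\nu\nu}\). The translates of \(\Gamma\) form a foliation, and hence
\[
\nu(H)=\dv_\Gamma\alpha-|\alpha|^2-|h|^2-\operatorname{Ric}(\nu,\nu).
\]
Together with the Gauss equation, this gives the first of the following identities. The other two come from splitting the divergence into tangential and normal parts:
\[
\begin{aligned}
R_{\hat g}+2\dv_\Gamma\alpha&=R_g+H^2+|h|^2+2|\alpha|^2+2\nu(H),\\
\dv_\Gamma X^\top&=\dv X-HX_\nu-\nu(X_\nu)+\ip X\alpha,\\
\dv_\Gamma\zeta&=(\dv k)(\nu)-\nu(k_{\nu\nu})+\ip{\zeta+\zeta'}{\alpha}-Hk_{\nu\nu}+\ip{k^\top}{h}.
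\end{aligned}
\]
Since \(|\widehat X|^2=|X^\top|^2+2\ip{X}{\alpha-\zeta}+|\alpha-\zeta|^2\), we obtain
\[
\begin{aligned}
S(\hat g,\widehat X)={}&R_g+2\dv X-|X^\top|^2+2\ip X\zeta+2\nu(\Theta)-2(\dv k)(\nu)\\
&+\bigl[H^2-2HX_\nu+2Hk_{\nu\nu}\bigr]+\bigl[|h|^2-2\ip{k^\top}{h}\bigr]\\
&+\bigl[2|\alpha|^2-2\ip{\zeta+\zeta'}{\alpha}-|\alpha-\zeta|^2\bigr].
\end{aligned}
\]
The three brackets equal \(\Theta^2-(X_\nu-k_{\nu\nu})^2\), \(|h-k^\top|^2-|k^\top|^2\), and \(|\alpha-\zeta'|^2-|\zeta|^2-|\zeta'|^2\), respectively. Collecting terms proves the lemma.
\end{proof}

We also record that, for a two-tensor \(\ell\), any hypersurface \(\Gamma\), and \(U\in T\Gamma\),
\begin{equation}\label{eq:tangential-div}
(\dv_\Gamma\ell)(U)=(\dv\ell)(U)-(\nabla_\nu\ell)(\nu,U)-H\ell(\nu,U)-\ell(hU,\nu).
\end{equation}

\subsection{Iteration and the function \texorpdfstring{\(Q\)}{Q}}

Fix an orthonormal basis \(e_1,\dots,e_n\) of \(\R^n\). Let \(\mathcal A\to M\) be the compact bundle of linear maps \(A:\R^n\to T_xM\) of operator norm at most one. For \(A\in\mathcal A\), write
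\[
v_i=Ae_i,\qquad \Pi U=U-\ip U{v_1}v_1.
\]
By \emph{data} we mean a quadruple \((k,\ell,X,\Psi)\) consisting of two two-tensors, a vector field, and a map \(\Psi:M\to\R^n\), all smooth. Given data, define on \(\mathcal A\)
\begin{equation}\label{eq:Q}
\begin{aligned}
Q={}&S(g,X)+|\Psi|^2-2\tr(d\Psi\circ A)+2\ip WX\\
&-|k|^2-2(\dv k)(v_1)-2\mathcal D-4n|\ell|^2,
\end{aligned}
\end{equation}
where \(W=k^tv_1+\Pi\ell^tv_2\) and
\[
\begin{aligned}
\mathcal D={}&(\dv\ell)(v_2)-(\nabla_{v_1}\ell)(v_1,v_2)-\bigl(\tr k-k(v_1,v_1)\bigr)\ell(v_1,v_2)\\
&-\ell(\Pi kv_2,v_1)-\ell\bigl(\Pi(k-k^t)v_1,v_2\bigr).
\end{aligned}
\]
The tensor \(\ell\) is needed only for the flatness of the level sets in Theorem~\ref{thm:dec}. For Theorem~\ref{thm:main}, one may take \(\ell=0\), and hence \(\mathcal D=0\), throughout.

Embed \(M\) in a closed oriented \(n\)-manifold \(\widehat M\) by doubling a smooth neighborhood, and extend \(g\) and the data smoothly. Put \((g_0,X_0)=(g,X)\), \(k_1=k\), \(k_2=\ell\), and \(k_i=0\) for \(i\geq3\). Given functions \(u_1,\dots,u_n\) on \(\widehat M\), define inductively \(v_i\), \(\Theta_i\), and \((g_i,X_i)\) to be the objects \(v\), \(\Theta(u_i)\), and \((\hat g,\widehat X)\) of the previous subsection for \((g_{i-1},X_{i-1},k_i)\) and \(u_i\).

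\begin{lemma}\label{lem:iteration}
The formula \(Ae_i=v_i\) defines a section of \(\mathcal A\). Moreover, \(S(g_n,X_n)\geq Q(A)\), where \(Q\) is formed with \(\Psi=-(\Theta_1,\dots,\Theta_n)\).
\end{lemma}

\begin{proof}
Since \(g_i^{-1}=g_{i-1}^{-1}-v_i\otimes v_i\), we have \(\sum_iv_i\otimes v_i\leq g^{-1}\). This is the first assertion.

Add the \(n\) identities of Lemma~\ref{lem:identity}, keeping the last two squares only for \(i=1\). This proves the inequality if \(\ell=0\). In general, the second step contributes in addition
\begin{equation}\label{eq:second-step}
-|\ell|_{g_1}^2+2\ell(X_1,v_2)-2(\dv_{g_1}\ell)(v_2).
\end{equation}
On the first graph, \(X_1=X^\top+(\zeta'-\zeta)+(\alpha-\zeta')\), and the first two summands have horizontal parts \(\Pi X\) and \(\Pi(k-k^t)v_1\). Expand \(\dv_{g_1}\ell\) by \eqref{eq:tangential-div} and replace \(h\) by \(k^\top\). As \(|v_2|_{g_1}\leq1\), the expression \eqref{eq:second-step} is at least
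\[
2\ell(\Pi X,v_2)-2\mathcal D-|\ell|^2-2|\ell|\,|\alpha-\zeta'|-2(1+\sqrt n)\,|\ell|\,|h-k^\top|.
\]
The two retained squares absorb the last two terms, and \(2+(1+\sqrt n)^2\leq4n\).
\end{proof}

\begin{proposition}\label{prop:interior}
Suppose that \(Q>0\) on \(\mathcal A\). Suppose also that, for some \(r>0\), one has \(|\Psi|_\infty>3r\) on \(\partial M\) and
\[
Q\geq\frac{r^2}2,\qquad|d\Psi|\leq\frac{r^2}{32n}\qquad\text{over }\mathcal R:=\{r\leq|\Psi|_\infty\leq3r\}.
\]
Then \(\deg(\Psi,M^\circ,0)=0\).
\end{proposition}

\begin{proof}
By compactness, there are \(\varepsilon\in(0,r)\) and \(c\in(0,r^2/12)\) such that, whenever \(y\in\R^n\) and \(|y|_\infty\leq\varepsilon\), the function \(Q+|\Psi-y|^2-|\Psi|^2\) is at least \(c\) over \(M\) and at least \(r^2/3\) over \(\mathcal R\).

For every \(\Lambda>0\) there is a smooth odd nondecreasing function \(\sigma\) with
\begin{equation}\label{eq:sigma}
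\sigma=0\ \text{ on }[0,r],\qquad\sigma\geq\Lambda\ \text{ on }[2r,\infty),\qquad\sigma'\leq\frac{2(|\sigma|+r)^2}{r^2}.
\end{equation}
Indeed, for \(s\geq0\) take \(\sigma(s)=r\vartheta(s/r)/(1-\vartheta(s/r))\), where \(\vartheta\) rises from \(0\) to \(\Lambda/(\Lambda+r)\) on \([1,2]\) with slope at most two.

Fix \(\tau>0\), and put \(\Omega=\{x\in M:|\Psi|_\infty<3r\}\). For \(i=1,\dots,n\) in turn, use Lemma~\ref{lem:jang} to solve
\[
\Theta_i=\tau u_i-\Psi_i-\sigma_i(\Psi_i)\qquad\text{on }\widehat M,
\]
where \(\sigma_i\) satisfies \eqref{eq:sigma} with a constant \(\Lambda_i\). We choose \(\Lambda_i\) after \(g_{i-1}\) and \(X_{i-1}\) are known. By \eqref{eq:barrier}, we can take it so large that
\[
\pm\tau u_i>\varepsilon\qquad\text{on }\overline\Omega\cap\{\Psi_i=\pm3r\}.
\]
These sets cover \(\partial\Omega\). Thus \(u=(u_1,\dots,u_n)\) satisfies \(|u|_\infty>\varepsilon/\tau\) on \(\partial\Omega\), and the linear homotopy from \(u\) to \(\Psi\) has no zeros there. Hence \(\deg(u,\Omega,0)=\deg(\Psi,M^\circ,0)\).

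Consider a point of \(\Omega\) at which \(y=\tau u\) satisfies \(|y|_\infty\leq\varepsilon\). We have \(du_i(v_i)\geq0\) and \(\sigma_i(\Psi_i)(\Psi_i-y_i)\geq0\). Lemma~\ref{lem:iteration} therefore gives
\[
S(g_n,X_n)\geq Q(A)+|\Psi-y|^2-|\Psi|^2+\sum_i\bigl(\sigma_i^2-2\sigma_i'|d\Psi|\bigr).
\]
The sum vanishes outside \(\mathcal R\). On \(\mathcal R\), we have \(2\sigma_i'|d\Psi|\leq(\sigma_i^2+r^2)/(4n)\), so the sum is at least \(-r^2/4\). In both cases \(S(g_n,X_n)\geq c\).

Finally, \(|du_i|_{g_n}\leq1\). If the degree were nonzero, Lemma~\ref{lem:cube} would give \(c\leq8\pi^2n\tau^2/\varepsilon^2\). This fails for small \(\tau\), since \(c\) and \(\varepsilon\) do not depend on \(\tau\).
\end{proof}

\section{Approximate normals and boundary layers}\label{sec:boundary}

We may assume that \(q\) is smooth and that \(|q|=1\) near \(\partial M\). Extend each \(N_a\) smoothly to \(M\), with unit length near \(F_a\). Choose smooth functions \(t_a\leq0\) on \(M\) that vanish exactly on \(F_a\) and agree near \(F_a\) with the signed distance from a smooth extension of \(F_a\). Then \(|\nabla t_a|=1\) near \(F_a\), and \(\nabla t_a=\nu_a\), \(\Delta t_a=H_a\) on \(F_a\). A partition of unity gives a vector field \(V\) with \(\ip V{\nu_a}>0\) on every \(F_a\).

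Let \(\mathcal A_a\) be the set of \(A\in\mathcal A\) over \(F_a\) with \(AN_a=\nu_a\). Given data, define
\begin{equation}\label{eq:B}
B_a=H_a-\tr(dN_a\circ A)+\ip{W-X}{\nu_a}+\ip\Psi{N_a}\qquad\text{on }\mathcal A_a.
\end{equation}
Since \(A\) has norm at most one, \(AN_a=\nu_a\) implies \(A^*\nu_a=N_a\). Thus \(A\) maps \(N_a^\perp\) into \(TF_a\). It follows that \(\tr(dN_a\circ A)\) does not depend on the extension of \(N_a\) and is at most \(\|dN_a\|_{\tr}\).

When \((X,\Psi)\) is replaced by \((X+X',\Psi+\Psi')\), the function \(Q\) increases by
\begin{equation}\label{eq:increment}
2\dv X'-2\tr(d\Psi'\circ A)+2\ip{W-X}{X'}+2\ip\Psi{\Psi'}+|\Psi'|^2-|X'|^2.
\end{equation}
The aim of this section is to show that \(Q\) and the \(B_a\) cannot all be positive.

\subsection{Normals near strata of codimension at least three}

Let \(K\) be the union of these strata. Two faces may meet along \(K\) without sharing an edge, and then \eqref{eq:angle} says nothing about their normals. The following Hardy-type estimate lets us change the \(N_a\) near \(K\) at small cost.

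\begin{lemma}\label{lem:hardy}
For all \(\varepsilon,s_0>0\), there are a smooth function \(s\geq0\) and a smooth vector field \(Z\) on \(M\) such that \(s>s_0\) on \(K\) and
\begin{equation}\label{eq:hardy}
\dv Z\geq\varepsilon^{-1}|Z|^2-\varepsilon\quad\text{on }M,\qquad
-\ip Z{\nu_a}\geq\varepsilon^{-1}(s+|ds|)\quad\text{on }F_a.
\end{equation}
\end{lemma}

\begin{proof}
Call a compact set negligible if the statement holds with that set in place of \(K\). The sum of two pairs satisfying \eqref{eq:hardy} for \(\varepsilon/2\) satisfies it for \(\varepsilon\). Hence finite unions of negligible sets are negligible. For the same reason, a compact set \(K''\) is negligible if some \(K'\subset K''\) and all compact subsets of \(K''\setminus K'\) are: first choose a pair \((s,Z)\) for \(K'\), and then a second pair for \(K''\cap\{s\leq s_0\}\). By induction on the dimension of the strata, it suffices to show that each point of \(K\) has a negligible neighborhood in its own stratum.

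Take a chart in which \(M=\mathcal C\times\R^d\), and let \(z\in\R^{n-d}\) be the coordinate on the first factor. Here \(n-d\geq3\). Let \(-V_0\) be a unit vector in the interior of \(\mathcal C\). Let \(\chi\) be a cutoff in the chart, equal to one near the origin and supported in \(\{|z|<1/2\}\). For \(\gamma,\delta\in(0,1/2)\), put \(\rho=(|z|^2+\delta^2)^{1/2}\) and
\[
Z=\gamma\chi^2\Bigl(\frac{2z}{\rho^2}-\frac{V_0}\rho\Bigr),\qquad s=\gamma^2\chi^3\log\frac1\rho.
\]
The field in parentheses has Euclidean divergence at least \((2(n-d-2)-1)\rho^{-2}\geq\rho^{-2}\), and the field \(z\) is tangent to the faces. With constants independent of \(\gamma\) and \(\delta\), we get
\[
\dv Z\geq\gamma\Bigl(\frac{\chi^2}{\rho^2}-\frac{C\chi}\rho\Bigr)\geq\gamma\Bigl(\frac{\chi^2}{2\rho^2}-C'\Bigr),\qquad|Z|\leq\frac{C\gamma\chi^2}\rho,
\]
and on the faces
\[
-\ip Z{\nu_a}\geq\frac{c\gamma\chi^2}\rho,\qquad s+|ds|\leq\frac{C\gamma^2\chi^2}\rho.
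\]
Thus \eqref{eq:hardy} holds for small \(\gamma\), uniformly in \(\delta\). For small \(\delta\), we then have \(s>s_0\) on \(\{z=0,\ \chi=1\}\).
\end{proof}

\begin{lemma}\label{lem:normals}
Suppose that \(Q>0\) and all \(B_a>0\). Then \(X\) and the \(N_a\) can be changed so that these inequalities and \eqref{eq:degree} persist, and
\begin{equation}\label{eq:strict-angle}
\ip{\nu_a}{\nu_b}<\ip{N_a}{N_b}\qquad\text{on all of }F_a\cap F_b,\quad a\neq b.
\end{equation}
\end{lemma}

\begin{proof}
Distinct faces have distinct normals at a common point. So we can choose \(s_0\) with \(2/s_0<|\nu_a-\nu_b|\) on every \(F_a\cap F_b\), \(a\neq b\). Take \((s,Z)\) from Lemma~\ref{lem:hardy}. Replace \(X\) by \(X+Z\), and near \(F_a\) replace \(N_a\) by
\[
\widetilde N_a=\frac{y_a}{|y_a|},\qquad y_a=N_a+(s+\varepsilon)q.
\]
Since \(\ip q{N_a}>0\), we have \(\ip q{\widetilde N_a}>0\) and \(|y_a|>\max\{1,s\}\). On \(F_a\cap F_b\),
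\[
|\widetilde N_a-\widetilde N_b|\leq\frac{|y_a-y_b|}{\sqrt{|y_a||y_b|}}=\frac{|N_a-N_b|}{\sqrt{|y_a||y_b|}}<|\nu_a-\nu_b|.
\]
The last step uses \eqref{eq:angle} at edge points and \(s>s_0\) on \(K\). This proves \eqref{eq:strict-angle}.

Let \(c>0\) be a lower bound for the original \(Q\) and \(B_a\). The constants below do not depend on \(\varepsilon\), \(s\), or \(Z\). By \eqref{eq:increment}, the new \(Q\) is at least \(c+2\dv Z-|Z|^2-C|Z|\), which is positive for small \(\varepsilon\) by \eqref{eq:hardy}. On \(F_a\),
\[
|\widetilde N_a-N_a|+|d\widetilde N_a-dN_a|\leq C(\varepsilon+s+|ds|).
\]
If \(\widetilde A\in\mathcal A\) and \(\widetilde A\widetilde N_a=\nu_a\), compose \(\widetilde A\) with the plane rotation taking \(N_a\) to \(\widetilde N_a\). The result is an element of \(\mathcal A_a\) within \(C(\varepsilon+s)\) of \(\widetilde A\). Hence the new \(B_a\) is at least \(c-C(\varepsilon+s+|ds|)-\ip Z{\nu_a}\), which is also positive for small \(\varepsilon\).
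\end{proof}

\subsection{The boundary layer}

We now give each face its own layer. Where two layers overlap, their interaction has a favorable sign by \eqref{eq:strict-angle}, so the corners need not be rounded.

\begin{proposition}\label{prop:strict}
There are no data with \(Q>0\) on \(\mathcal A\) and \(B_a>0\) on every \(\mathcal A_a\).
\end{proposition}

\begin{proof}
Suppose otherwise. By Lemma~\ref{lem:normals}, we may assume \eqref{eq:strict-angle}. For large \(\beta\), set
\[
\lambda_a=\beta^4e^{\beta t_a},\qquad\mathcal F=\sum_a\lambda_a,\qquad
X_1=X+\sum_a\lambda_a\nabla t_a,\qquad\Psi_1=\Psi+\sum_a\lambda_aN_a.
\]
Constants are independent of \(\beta\). By \eqref{eq:increment}, the function \(Q_1\) for the new data is
\begin{equation}\label{eq:layer}
Q_1=Q+2\sum_a\lambda_a\bigl(\beta G_a+\widehat B_a\bigr)+\sum_{a,b}\lambda_a\lambda_b\bigl(\ip{N_a}{N_b}-\ip{\nabla t_a}{\nabla t_b}\bigr),
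\end{equation}
where
\[
\begin{aligned}
G_a&=|\nabla t_a|^2-dt_a(AN_a),\\
\widehat B_a&=\Delta t_a-\tr(dN_a\circ A)+\ip{W-X}{\nabla t_a}+\ip\Psi{N_a}.
\end{aligned}
\]
Near \(F_a\) we have \(G_a\geq0\). Over \(F_a\), it vanishes only on \(\mathcal A_a\), where \(\widehat B_a=B_a>0\). By compactness, \(\beta G_a+\widehat B_a\geq c>0\) over a fixed neighborhood of \(F_a\) for all large \(\beta\). Outside this neighborhood, \(\lambda_a\) is exponentially small in \(\beta\). Likewise, the coefficient of \(\lambda_a\lambda_b\) in \eqref{eq:layer} is nonnegative on a fixed neighborhood of \(F_a\cap F_b\), by \eqref{eq:strict-angle} if \(a\neq b\) and trivially if \(a=b\). Outside it, \(\lambda_a\lambda_b\) is exponentially small. Consequently,
\[
Q_1\geq c(1+\mathcal F),\qquad\ip{\Psi_1}q\geq c\mathcal F-C,
\]
where the second inequality follows from \eqref{eq:degree}.

Next put \(\rho=\beta^{-1}\exp(\mathcal F/\beta^2)\) and \(\Psi_2=\Psi_1+\rho q\). Since \(|d\mathcal F|\leq C\beta\mathcal F\), we have \(|d\rho|\leq C\rho\mathcal F/\beta\). By \eqref{eq:increment}, the function \(Q_2\) for \((X_1,\Psi_2)\) satisfies
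\[
Q_2\geq c(1+\mathcal F)+\rho(c\mathcal F-C)+\rho^2|q|^2\geq\frac c2+\rho^2|q|^2
\]
for large \(\beta\). Here we used that \(\rho\leq2/\beta\) wherever \(c\mathcal F<C\).

We check the remaining hypotheses of Proposition~\ref{prop:interior} with \(r=e^\beta\). Everywhere, \(\mathcal F+|\Psi_1|\leq C\beta^4\) and \(|d\Psi_1|\leq C\beta^5\). On \(\partial M\) we have \(\mathcal F\geq\beta^4\), so \(\rho\geq\beta^{-1}e^{\beta^2}\). Thus \(|\Psi_2|_\infty>3r\) and \(\ip{\Psi_2}q>0\) on \(\partial M\), and \(\Psi_2\) has the same degree as \(q\).

Where \(\mathcal F\leq\beta^3\), we have \(|\Psi_2|\leq C(\beta^3+\beta^{-1}e^\beta)<r\). So \(\mathcal F>\beta^3\) on \(\{r\leq|\Psi_2|_\infty\leq3r\}\). This set is therefore close to \(\partial M\), and on it \(|q|=1\) and \(r-C\beta^4\leq\rho\leq Cr\). Hence, on this set and for large \(\beta\),
\[
Q_2\geq\rho^2\geq\frac{r^2}2,\qquad|d\Psi_2|\leq C\beta^5+C\beta^3r\leq\frac{r^2}{32n}.
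\]
Proposition~\ref{prop:interior} now contradicts \eqref{eq:degree}.
\end{proof}

\section{Proof of the main theorems}\label{sec:rigidity}

\subsection{Lagrange multipliers}

A dot denotes the derivative along a linear variation of the data. The metric and the \(N_a\) stay fixed. We write \(d\mathrm{vol}\) and \(d\sigma\) for the Riemannian measures on \(M\) and on the faces.

\begin{proposition}\label{prop:multiplier}
Suppose that the data \((k,0,X,\Psi)\) satisfy \(Q\geq0\) and all \(B_a\geq0\). Then there are finite nonnegative measures \(\mathfrak m\) on \(\mathcal A\) and \(\mathfrak m_a\) on \(\mathcal A_a\), a smooth function \(\omega>0\), and a smooth vector field \(Y\) with \(|Y|\leq\omega\), having the following properties.
\begin{enumerate}
\item[(i)] \(Q=0\) \(\mathfrak m\)-almost everywhere, \(B_a=0\) \(\mathfrak m_a\)-almost everywhere, and for every variation
\begin{equation}\label{eq:multiplier}
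\int\dot Q\,d\mathfrak m+2\sum_a\int\dot B_a\,d\mathfrak m_a=0.
\end{equation}
\item[(ii)] The projections of \(\mathfrak m\) and \(v_1\mathfrak m\) to \(M\) are \(\omega\,d\mathrm{vol}\) and \(Y\,d\mathrm{vol}\). The projections of \(\mathfrak m_a\) and \(v_1\mathfrak m_a\) to \(F_a\) are \(\omega\,d\sigma\) and \(Y\,d\sigma\).
\item[(iii)] For every tangent vector \(U\),
\begin{equation}\label{eq:parallel}
\nabla_UY=\omega\,kU-\ip XUY,\qquad U(\omega)=k(U,Y)-\ip XU\omega,
\end{equation}
and
\begin{equation}\label{eq:flux}
\ip Y{\nu_a}=\omega\ip{e_1}{N_a}\qquad\text{on }F_a.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The tuples \((tQ+\dot Q,\ tB_a+\dot B_a)\), for \(t\in\R\) and arbitrary variations, form a linear space of continuous functions on the compact disjoint union of \(\mathcal A\) and the \(\mathcal A_a\). None of them is strictly positive. Otherwise, moving the data by \(\varepsilon\) times the variation would give
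\[
Q+\varepsilon\dot Q+O(\varepsilon^2)\geq\varepsilon(tQ+\dot Q)+O(\varepsilon^2)>0
\]
for small \(\varepsilon>0\), and similarly for \(B_a\), contrary to Proposition~\ref{prop:strict}. By the Hahn--Banach and Riesz theorems, some nonzero nonnegative measure \((\mathfrak m,2\mathfrak m_a)\) annihilates this space. This proves (i).

Let \(\bar m,\bar Y,\bar m_a,\bar Y_a\) be the projections of \(\mathfrak m,v_1\mathfrak m,\mathfrak m_a,v_1\mathfrak m_a\). Then \(|\bar Y|\leq\bar m\) and \(|\bar Y_a|\leq\bar m_a\). Varying \(X\) by \(Z\) and \(k\) by \(\kappa\) in \eqref{eq:multiplier} gives
\begin{align}
\int\bigl(\dv Z-\ip XZ\bigr)\,d\bar m+\int k(Z,d\bar Y)&=\sum_a\int\ip Z{\nu_a}\,d\bar m_a,\label{eq:vary-X}\\
\int\ip k\kappa\,d\bar m+\int\bigl(\dv\kappa-\kappa(X,\cdot)\bigr)(d\bar Y)&=\sum_a\int\kappa(\nu_a,d\bar Y_a).\label{eq:vary-k}
\end{align}
Since \(\kappa\) need not be symmetric, \((\bar m,\bar Y)\) solves \eqref{eq:parallel} on \(M^\circ\) in the sense of distributions. This system expresses all first derivatives linearly in terms of the unknowns. Hence \((\bar m,\bar Y)=(\omega,Y)\,d\mathrm{vol}\) on \(M^\circ\), with \((\omega,Y)\) smooth. Integrating \eqref{eq:parallel} along rays from an interior point of a convex chart extends \((\omega,Y)\) smoothly to \(M\).

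Take \(Z=\varepsilon\sum_ae^{t_a/\varepsilon}\nabla t_a\) in \eqref{eq:vary-X}. As \(\varepsilon\to0\), this field tends to zero uniformly, and its divergence tends boundedly to \(\sum_a\mathbf 1_{F_a}\). Thus \(\bar m(\partial M)=0\). Integration by parts now turns \eqref{eq:vary-X} into
\[
\sum_a\int_{F_a}\ip Z{\nu_a}\,\omega\,d\sigma=\sum_a\int\ip Z{\nu_a}\,d\bar m_a.
\]
Taking for \(Z\) arbitrary multiples of \(V\), we see that no \(\bar m_a\) charges an intersection of two faces, and that \(\bar m_a=\omega\,d\sigma\). In the same way, \eqref{eq:vary-k} gives \(\bar Y_a=Y\,d\sigma\). This proves (ii). Equation \eqref{eq:flux} follows because \(\ip{v_1}{\nu_a}=\ip{e_1}{N_a}\) on \(\mathcal A_a\).

If \(\omega\) vanished at a point, then so would \(Y\). By \eqref{eq:parallel}, both would vanish identically, and all the measures would be zero. Hence \(\omega>0\).
\end{proof}

\begin{lemma}\label{lem:null}
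Let \((\omega,Y)\) solve \eqref{eq:parallel} with \(X=0\) and \eqref{eq:flux}, with \(\omega>0\) and \(|Y|\leq\omega\). Then \(|Y|=\omega\). Any two such pairs are constant multiples of each other.
\end{lemma}

\begin{proof}
By \eqref{eq:parallel}, \(\omega^2-|Y|^2\) is constant. If it is positive, choose \(\delta>0\) with \(|Y-\delta V|<\omega\). For the data \((0,0,t(Y-\delta V),t\omega e_1)\), we have
\[
Q=t^2\bigl(\omega^2-|Y-\delta V|^2\bigr)+O(t),\qquad B_a=t\delta\ip V{\nu_a}+O(1).
\]
For large \(t\), this contradicts Proposition~\ref{prop:strict}.

The sum of two such pairs \((\omega,Y)\) and \((\omega',Y')\) is a third one, so \(|Y+Y'|=\omega+\omega'\). Thus \(Y/\omega=Y'/\omega'\), and \eqref{eq:parallel} gives \(d\log(\omega'/\omega)=0\).
\end{proof}

\subsection{The function \texorpdfstring{\(u\)}{u}}

Assume the hypotheses of Theorem~\ref{thm:dec}, and take \(e_1=e\). Consider the data
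\begin{equation}\label{eq:base}
\bigl(k,\,0,\,0,\,-(\tr k)e\bigr).
\end{equation}
For these data, \(Q=2\mu-2J(v_1)\geq0\). On \(\mathcal A_a\), the vector \(v_1\) has normal component \(\cos\theta_a\) and tangential part of length at most \(\sin\theta_a\). Hence
\[
B_a=H_a-\tr(dN_a\circ A)-\cos\theta_a\tr k+k(\nu_a,v_1)
\]
is at least the difference of the two sides of \eqref{eq:tilted}. Let \((\omega,Y)\) be given by Proposition~\ref{prop:multiplier}. By Lemma~\ref{lem:null}, \(\xi=Y/\omega\) is a unit vector field, and \(\ip\xi{\nu_a}=\cos\theta_a\). Parts (i) and (ii) of the proposition give \(\mu=J(\xi)\) and equality in \eqref{eq:tilted}.

For any smooth function \(\varphi\), equations \eqref{eq:increment}, \eqref{eq:parallel}, and \eqref{eq:flux} show that the data
\begin{equation}\label{eq:family}
\bigl(k,\,0,\,\varphi Y,\,(\varphi\omega-\tr k)e\bigr)
\end{equation}
have the same \(B_a\) as \eqref{eq:base}, and
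\begin{equation}\label{eq:family-Q}
Q=2\mu-2J(v_1)+2\omega\,d\varphi(\xi-v_1).
\end{equation}

\begin{lemma}\label{lem:exact}
There is a smooth function \(u\) with \(\nabla u=Y\). Consequently, \(\nabla^2u=|\nabla u|\,k\).
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:multiplier} to \eqref{eq:family} with \(\varphi=1\). We obtain a pair \((\omega',Y')\) solving \eqref{eq:parallel} with \(X=Y\). The function \(\rho=\omega\omega'-\ip Y{Y'}\geq0\) satisfies \(\nabla\rho=-\rho Y\), so it is either positive everywhere or identically zero. In the first case, take \(u=-\log\rho\). In the second, \(Y'=\omega'\xi\), and \eqref{eq:parallel} shows that \(u=\log(\omega/\omega')\) has gradient \(Y\).
\end{proof}

\begin{lemma}\label{lem:edges}
Equality holds in \eqref{eq:angle}.
\end{lemma}

\begin{proof}
Suppose that the inequality is strict at an edge point \(x\in F_a\cap F_b\). Put \(t=t_a+t_b\) and \(N=N_a+N_b\), so that \(|N|>|\nabla t|>0\) near \(x\). Let \(\chi\geq0\) be supported in a small neighborhood of \(x\), with \(\chi(x)=1\), and put \(\varphi=\chi e^{t/\delta}\). Vary the data \eqref{eq:base} by
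\[
\dot X=\varphi|N|\frac{\nabla t}{|\nabla t|},\qquad\dot\Psi=\varphi N.
\]
The terms of order \(\delta^{-1}\) in \(\dot Q\) add up to \(2\delta^{-1}\varphi\bigl(|N||\nabla t|-dt(AN)\bigr)\geq0\). Hence
\[
\int\dot Q\,d\mathfrak m\geq-C\int_{\operatorname{supp}\chi}e^{t/\delta}\,d\mathrm{vol}\geq-C\delta^2.
\]
On both faces, \(\dot B=\frac12\varphi|N|(|N|-|\nabla t|)\), whose integral is at least \(c\delta\). For small \(\delta\), this contradicts \eqref{eq:multiplier}.
\end{proof}

We have now proved all of Theorem~\ref{thm:dec} except the flatness of the level sets. This is enough for Theorem~\ref{thm:main}.

\subsection{Euclidean and hyperbolic rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first note that no nonzero \(w\in\R^n\) is orthogonal to \(N_a\) on \(F_a\) for every \(a\). Otherwise \((1-s)q+sw\) would be a homotopy from \(q\) to a constant map with no zeros on \(\partial M\).

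Suppose that \(p=0\). The previous subsection applies with \(k=0\) and any unit vector \(e\). It gives a parallel unit field \(\xi_e\) with \(\ip{\xi_e}{\nu_a}=\ip e{N_a}\). Define \(Aw=\sum_iw_i\xi_{e_i}\) for \(w\in\R^n\). Then \(\ip{Aw}{\nu_a}=\ip w{N_a}\), so \(A\) is injective. Thus \(A\) is a parallel frame, and \(g\) is flat. For any unit vector \(e\), write \(\xi_e=Aw\) with \(w\) constant. Then \(w-e\) is orthogonal to all the \(N_a\), so \(w=e\). Hence \(A\) is an isometry, and \(AN_a=\nu_a\).

On the universal cover \(\widetilde M\), the parallel one-form \(A^{-1}\) is the differential of a local isometry \(\Phi:\widetilde M\to\R^n\), and \(d\Phi(\nu_a)=N_a\). So \(dN_a\) is the shape operator of \(F_a\). Its trace \(H_a\) is at least its trace norm, and hence it is positive semidefinite. Near a boundary point, the image under \(\Phi\) of a small neighborhood is the region above the graph of a maximum of finitely many smooth functions. This maximum is semiconvex and has nonnegative Hessian almost everywhere, so it is convex. It follows that \(\Phi\) takes shortest paths in \(\widetilde M\) to straight segments. Therefore \(\Phi\) preserves distances and has convex image.

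Deck transformations preserve \(d\Phi\), so they act by translations of this convex set. The vector of such a translation is orthogonal to all the \(N_a\), and is therefore zero. Thus \(\widetilde M=M\). If the \(N_a\) are constant, the boundary of \(\Phi(M)\) lies in finitely many hyperplanes, so \(\Phi(M)\) is a polytope. This proves the theorem for \(p=0\), with \(c=1\).

Now suppose that \(p\neq0\). The hypotheses of Theorem~\ref{thm:dec} hold with \(k=|p|g\) and \(e=p/|p|\). By \eqref{eq:parallel}, \eqref{eq:flux}, and Lemma~\ref{lem:null},
\[
\nabla^2\omega=|p|^2\omega\,g,\qquad|\nabla\omega|=|p|\omega,\qquad\nu_a(\omega)=\omega\ip p{N_a}.
\]
The metric \(\bar g=\omega^{-2}g\) has the same angles as \(g\), and
\[
\begin{aligned}
R_{\bar g}&=\omega^2R_g+2(n-1)\omega\Delta\omega-n(n-1)|\nabla\omega|^2=\omega^2\bigl(R_g+n(n-1)|p|^2\bigr)\geq0,\\
\bar H_a&=\omega H_a-(n-1)\nu_a(\omega)\geq\omega\|dN_a\|_{\tr,g}=\|dN_a\|_{\tr,\bar g}.
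\end{aligned}
\]
By the first part, \(\bar g=\Phi^*g_{\R^n}\) with \(\Phi\) as in the theorem. Moreover,
\[
\nabla_{\bar g}^2(\omega^{-1})=-\omega^{-2}\nabla^2\omega+\omega^{-3}|\nabla\omega|^2g=0.
\]
So \(\omega^{-1}\) is an affine function of \(\Phi\). Its Euclidean normal derivative along \(F_a\) is \(-\ip p{N_a}\), and hence its gradient is \(-p\). Thus \(\omega^{-1}=c-\ip p\Phi\).
\end{proof}

\subsection{Flatness of the level sets}

We return to the setting of Theorem~\ref{thm:dec} and write \(\Sigma_t=\{u=t\}\). Call \(t\) regular if \(du\) is nonzero along the stratum through each point of \(\Sigma_t\). The points where this fails form a closed set, so by Sard's theorem the regular values form an open set of full measure. Near a point of a regular level, we may use \(u\) as a coordinate on the factor \(\R^d\). Hence a regular level is locally a convex polyhedral cone and has finitely many components. Near it, there is a vector field \(T\) tangent to all faces with \(du(T)=1\).

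\begin{lemma}\label{lem:span}
Let \(\Sigma\) be a component of a regular level \(\Sigma_t\). There is no unit vector \(w\perp e\) such that \(\ip w{N_a}=0\) on \(\Sigma\cap F_a\) for every \(a\).
\end{lemma}

\begin{proof}
Suppose that \(w\) is such a vector. Let \(Z\) be a small positive multiple of \(V-du(V)T\). On a neighborhood \(U\) of \(\Sigma\), whose closure meets \(\Sigma_t\) only in \(\Sigma\), we have
\[
du(Z)=0,\qquad|Z|\leq\tfrac12,\qquad\ip Z{\nu_a}+\ip w{N_a}\geq0\quad\text{on }U\cap F_a.
\]
Put \(y=u-t\), and choose \(\delta>0\) with \(|y|>3\delta\) on the boundary of \(U\) in \(M\). Let \(\chi(y)\in[0,1]\) equal one on \([-\delta,\delta]\) and vanish outside \([-2\delta,2\delta]\). Let \(f(y)\) be smooth and odd, positive on \((0,3\delta)\), nonincreasing on \([2\delta,\infty)\), and zero on \([3\delta,\infty)\).

Start from the data \eqref{eq:family} with \(\varphi=\Lambda y\), \(\Lambda>0\). By \eqref{eq:family-Q}, they satisfy \(Q\geq0\) and \(B_a\geq0\). On \(U\), add
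\[
X'=-fT-s\chi Z,\qquad\Psi'=s\chi w,
\]
where \(s>0\). The functions \(B_a\) do not decrease. By \eqref{eq:increment}, the new data satisfy
\[
Q\geq2\Lambda yf-2f'-C|f|+\tfrac12s^2\chi^2-Cs(\chi+|\chi'|)\qquad\text{over }U,
\]
with \(C\) independent of \(s\) and \(\Lambda\). Choose \(s\) so large that the right-hand side is positive for \(|y|\leq\delta\), for every \(\Lambda\). Then choose \(\Lambda\) so large that it is nonnegative for \(|y|\geq\delta\). This is possible because \(yf\) has a positive lower bound for \(\delta\leq|y|\leq2\delta\), while \(\chi=0\) and \(f'\leq0\) for \(|y|\geq2\delta\).

Now \(Q\geq0\) and \(B_a\geq0\) everywhere, and \(Q>0\) over a neighborhood of \(\Sigma\). This contradicts Proposition~\ref{prop:multiplier}, whose measure \(\mathfrak m\) is carried by \(\{Q=0\}\) and projects to a positive density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
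It remains to prove that the level sets are flat. Fix a unit vector \(w\perp e\), and take \(e_1=e\), \(e_2=w\). Apply Proposition~\ref{prop:multiplier} to \eqref{eq:base}. By Lemma~\ref{lem:null}, we may normalize the measures so that they give the pair \((\omega,Y)\) above. Since \(|v_1|\leq1\) and its fiber averages equal the unit vector \(\xi\), we have \(v_1=\xi\) almost everywhere for \(\mathfrak m\) and for each \(\mathfrak m_a\). Then \(A^*\xi=e_1\), so \(v_2\perp\xi\).

Write the projections of \(v_2\mathfrak m\) and \(v_2\mathfrak m_a\) as \(\omega E\,d\mathrm{vol}\) and \(\omega E_a\,d\sigma\). The fields \(E\) and \(E_a\) are bounded, measurable, and tangent to the level sets, and \(\ip{E_a}{\nu_a}=\ip w{N_a}\).

Vary the second tensor in the direction of a tensor \(\ell\) with \(\ell(\xi,\cdot)=\ell(\cdot,\xi)=0\). Since \(k\) is symmetric, \eqref{eq:tangential-div} shows that \(\mathcal D=(\dv_\Sigma\ell)(v_2)\) almost everywhere, where \(\dv_\Sigma\) is the divergence on the level sets. Thus \eqref{eq:multiplier} becomes
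\[
\int_M(\dv_\Sigma\ell)(E)\,\omega\,d\mathrm{vol}=\sum_a\int_{F_a}\ell(\nu_a,E_a)\,\omega\,d\sigma.
\]
Replace \(\ell\) by \(\chi(u)\ell\), with \(\chi\) supported in the regular values. The gradient of \(u\) has length \(\omega\) on \(M\), and the gradient of \(u|_{F_a}\) has length \(\omega\sin\theta_a\). The coarea formula gives, for almost every \(t\),
\[
\int_{\Sigma_t}(\dv_\Sigma\ell)(E)=\sum_a\int_{\Sigma_t\cap F_a}\ell(\nu_a',E_a),
\]
where \(\nu_a'=(\nu_a-\cos\theta_a\,\xi)/\sin\theta_a\) is the outward conormal of \(\Sigma_t\). Using a countable \(C^1\)-dense family of tensors, we may take the exceptional set of \(t\) to be independent of \(\ell\). For the remaining \(t\), the field \(E\) is weakly parallel on \(\Sigma_t\). It is therefore smooth up to the boundary, and integration by parts gives \(E=E_a\) on \(\Sigma_t\cap F_a\). In particular, \(\ip E{\nu_a}=\ip w{N_a}\) there.

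Carry this out for \(w\) in a basis of \(e^\perp\). For almost every \(t\), we obtain \(n-1\) parallel fields on \(\Sigma_t\). If a nontrivial linear combination vanished at a point, it would vanish on a component of \(\Sigma_t\), contrary to Lemma~\ref{lem:span}. So these fields form a parallel frame, and \(\Sigma_t\) is flat. The union of these levels is dense in \(M\), and the curvature of the level sets is continuous on \(M\). Hence all level sets are flat.
\end{proof}

\end{document}
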